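\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.75,hscale=0.75]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\sO}{\mathscr O}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sL}{\mathscr L}
\newcommand{\sV}{\mathscr V}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\rC}{\mathrm C}
\newcommand{\rLC}{\mathrm{LC}}
\newcommand{\rc}{\mathrm c}
\newcommand{\rlc}{\mathrm{lc}}
\newcommand{\rB}{\mathrm B}
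\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title{Positivity for conductor divisors of \'etale sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that wild ramification obeys a positivity constraint which is uniform in the sheaf. On a smooth affine variety of characteristic $p$, the conductors of a local system of any rank along all divisorial valuations are the pole orders of finitely many regular functions, up to an error independent of the local system. Hence, on a normal projective variety with a fixed boundary, all conductor divisors become movable after adding one divisor $H$. We also show that the total Betti number of a local system with conductor divisor $C$ is at most its rank times the volume of $C+H$. On affine varieties this is optimal up to the choice of $H$. Resolution of singularities is not assumed.
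\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{}\label{introcurve}
Let $k$ be an algebraically closed field of characteristic $p>0$ and $\Lambda$ a finite field of characteristic $\ell\neq p$. Let $X$ be a smooth projective curve of genus $g$ over $k$ and $\sF$ a local system of $\Lambda$-modules on a dense affine open subset $U$. To each point of $X-U$, attach one plus the largest upper numbering slope of $\sF$. This defines a $\bQ$-divisor $\rC_X(\sF)$, about which two facts are classical. First, it is essentially arbitrary: by Riemann--Roch and Artin--Schreier theory, every effective divisor supported on $X-U$ lies within a bounded distance of some $\rC_X(\sF)$. Second, its degree controls cohomology: the Grothendieck--Ogg--Shafarevich formula gives
\begin{equation}\label{GOS}
\rB(U,\sF):=\sum_i\dim_\Lambda H^i_c(U,\sF)\leq\big(\deg\rC_X(\sF)+2g+2\big)\cdot\rk\sF .
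\end{equation}
This article determines what becomes of both facts in higher dimension.

\subsection{}\label{introcond}
Let $U$ be a smooth variety over $k$ of dimension $n\geq1$ and $\sV$ the set of divisorial valuations of its function field. For a local system $\sF$ on $U$ and $v\in\sV$, the two ramification filtrations of Abbes and Saito \cite{AS} give the \emph{conductor} $\rc_v(\sF)\in\bQ_{\geq1}$ and the \emph{logarithmic conductor} $\rlc_v(\sF)\in\bQ_{\geq0}$. They are the largest slopes of $\sF$ at $v$, and
$$\rlc_v(\sF)\leq\rc_v(\sF)\leq\rlc_v(\sF)+1 .$$
We have $\rc_v(\sF)=1$ exactly when $\sF$ is tame at $v$. Let $X$ be a normal projective compactification of $U$ and $D=\sum_iD_i$ the union of the components of codimension $1$ of $X-U$. The \emph{conductor divisor} and the \emph{logarithmic conductor divisor} of $\sF$ are the Weil $\bQ$-divisors
$$\rC_X(\sF)=\sum_i\rc_{D_i}(\sF)\cdot D_i\qquad\text{and}\qquad\rLC_X(\sF)=\sum_i\rlc_{D_i}(\sF)\cdot D_i .$$

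\subsection{}
On smooth varieties, Hu proved that conductor divisors can only decrease under pull-back \cite{Hu}, and Hu and Teyssier proved their lower semi-continuity in families \cite{HT1}. These results are ingredients of the Betti number estimates of \cite{HT2}, whose basic case is as follows.

\begin{theorem}[{\cite[Theorem 1.1]{HT2}}]\label{HTtheorem}
Assume that $X$ is smooth and $U=X-D$. There are polynomials $P_0,\dots,P_n$, with $P_i$ of degree $i$, such that every $\overline\bQ_\ell$-local system $\sF$ on $U$ satisfies
$$\dim H^j(U,\sF)\leq P_{\min(j,2n-j)}\big(\max_i\rlc_{D_i}(\sF)\big)\cdot\rk\sF .$$
\end{theorem}

This estimate uses only the largest coefficient of $\rLC_X(\sF)$. It leaves open which divisors occur as conductor divisors, and which invariant of a divisor should replace the degree in \eqref{GOS}.

\subsection{}
Meromorphic connections suggest an answer. Kedlaya showed that the irregularities of a flat connection along all divisorial valuations form a nef Cartier b-divisor \cite{Ked2}. This b-divisor is used in \cite{HT3} to bound de Rham cohomology on surfaces. For \'etale sheaves on surfaces, Kedlaya also gave a lower bound for the degree of the Swan divisor on a boundary curve \cite[Theorem 5.3.1]{Ked1}.

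The literal analogue of \cite{Ked2} is false in characteristic $p$. The Artin--Schreier sheaf of $x/t^p$ has logarithmic conductor $p$ along $t=0$. It has logarithmic conductor $p-1$ along the exceptional divisor of the blow-up of \emph{every} closed point of that line, so its b-divisor is not Cartier. Our first result says that the analogue holds for conductors up to an error which does not depend on the sheaf. For a finite dimensional subspace $W\subseteq\sO(U)$ containing $1$, put $\pol_v(W)=\max_{w\in W}(-v(w))$.

\begin{theorem}\label{thmA}
Let $U$ be a smooth affine variety over $k$ of dimension $\geq1$. There is a function $\epsilon:\sV\to\bR_{\geq0}$, depending only on $U$, with the following properties.
\begin{itemize}
\item[(i)] For every $\Lambda$ and every local system $\sF$ on $U$, there is a finite dimensional subspace $W\subseteq\sO(U)$ containing $1$ such that
\begin{equation}\label{approx}
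|\rc_v(\sF)-\pol_v(W)|\leq\epsilon(v)\qquad\text{for all }v\in\sV .
\end{equation}
\item[(ii)] Conversely, for every such subspace $W$, some direct sum $\sF$ of Artin--Schreier sheaves on $U$ satisfies \eqref{approx}.
\end{itemize}
\end{theorem}

The second result is the global counterpart. The invariant which replaces the degree is the volume $\vol(N)=\limsup_m n!\,h^0(X,\lfloor mN\rfloor)/m^n$.

\begin{theorem}\label{thmB}
Let $X$ be a normal projective variety over $k$ of dimension $n\geq1$, $U$ a smooth dense open subset, and $D$ as in \ref{introcond}. There is an effective ample Cartier divisor $H$ on $X$ such that, for every $\Lambda$ and every local system $\sF$ on $U$,
\begin{itemize}
\item[(i)] the linear system $\big|\lceil\rC_X(\sF)\rceil+H\big|$ has no fixed component;
\item[(ii)] we have
$$\rB(U,\sF)\leq\vol\big(\rC_X(\sF)+H\big)\cdot\rk\sF .$$
\end{itemize}
If $U$ is affine, there is moreover an integer $e$ such that
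\begin{itemize}
\item[(iii)] for every effective $\bQ$-divisor $N$ supported on $D$, some Artin--Schreier sheaf $\sL$ on $U$ satisfies $\rC_X(\sL)\leq N+eD$ and $\dim H^n_c(U,\sL)\geq\vol(N)$.
\end{itemize}
\end{theorem}

By reduction of a lattice modulo the maximal ideal, the statements about $\sF$ also hold for $\overline\bQ_\ell$-local systems. Part (i) imposes no constraint on curves. In higher dimension, it forces the conductors along the different components of $D$ to bound one another.

\begin{corollary}\label{corA}
Let $X$, $U$, $D$ and $H$ be as in Theorem \ref{thmB}. All constants below are independent of $\sF$.
\begin{itemize}
\item[(1)] If $\rC_X(\sF)\leq N$ for a Weil divisor $N$, then $\rC_X(\sF)\leq N-\Fix|N+H|$.
\item[(2)] Assume that $h^0(X,mD+H)$ is bounded as $m\to\infty$. This holds, for instance, for a negative definite curve on a smooth surface. Then the divisors $\rC_X(\sF)$ of all local systems on $U$ are bounded, and $\rB(U,\sF)\leq\mathrm{const}\cdot\rk\sF$.
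\item[(3)] Assume that $D\neq0$ is the support of an effective nef Cartier divisor of numerical dimension $\nu$. Then $\rB(U,\sF)\leq\mathrm{const}\cdot\max_i\rc_{D_i}(\sF)^\nu\cdot\rk\sF$.
\item[(4)] Assume that $U$ is affine and that $\Lambda$ contains the $p$-th roots of unity. For every effective $\bQ$-divisor $N$ with support equal to $D$,
$$\sup_{\rC_X(\sF)\leq mN}\frac{\rB(U,\sF)}{\rk\sF}=\vol(N)\,m^n+O(m^{n-1}).$$
\end{itemize}
\end{corollary}

On a torus, the error term disappears for Euler characteristics. A primitive vector $\nu\in\bZ^n$ defines a monomial valuation on $\mathbb G_m^n$. To a local system $\sF$ on $\mathbb G_m^n$, attach the compact convex set
$$\Delta(\sF)=\{\xi\in\bR^n\ :\ -\langle\xi,\nu\rangle\leq\rlc_\nu(\sF)\ \text{for all primitive }\nu\}.$$

\begin{corollary}\label{corB}
We have $|\chi_c(\mathbb G_m^n,\sF)|\leq n!\,\mathrm{Vol}(\Delta(\sF))\cdot\rk\sF$.
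\end{corollary}

This extends to all local systems the Newton polyhedron bound of Adolphson and Sperber for exponential sums \cite{AdS}.

\begin{remark}
The proofs have three ingredients.
\begin{itemize}
\item[a)] The conductor is the growth rate of the Taylor coefficients of functions on the monodromy cover. This is a form of the description of ramification by splitting over small discs, which goes back to \cite{Del84,AS}. We derive the version we need from the results of Saito and Hu on restriction to curves. The Taylor coefficients are regular functions, and positivity comes from this fact.
\item[b)] Extracting $p$-th roots compresses infinitely many Taylor coefficients into one linear system. This is the mechanism behind the global generation of test ideals \cite{BMS,Mus}, and Theorem \ref{thmA} is modelled on Demailly's approximation theorem \cite{Dem}.
\item[c)] We bound cohomology by twisting with an Artin--Schreier sheaf and using the stationary phase method \cite{Lau}. The semi-continuity step is a standard use of Artin's vanishing theorem; see \cite{Katz,WZ} for related arguments. The phase is $\sum y_ig_i^p$, with the $g_i$ in the linear system given by b). For this phase the contribution at infinity vanishes, although the compactification is singular and depends on $\sF$.
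\end{itemize}
The divisor $H$ is not made explicit, and it depends on $p$. We do not prove an analogue of Theorem \ref{thmB}(i) for Swan divisors.
\end{remark}

\section{Notation}

\subsection{}
A \emph{variety} is an integral separated scheme of finite type over an algebraically closed field of characteristic $p$, which is $k$ unless another field is named. A \emph{local system} is a non-zero locally constant constructible sheaf of $\Lambda$-modules. Its \emph{monodromy cover} is the smallest connected Galois \'etale cover which trivializes it. When Artin--Schreier sheaves $\sL_\psi(f)$ appear, $\Lambda$ contains the $p$-th roots of unity and $\psi:\mathbb F_p\to\Lambda^\times$ is a fixed non-trivial character. Enlarging $\Lambda$ changes neither conductors nor Betti numbers.

\subsection{}\label{notpol}
Divisorial valuations have value group $\bZ$. Let $K=k(U)$, let $v\in\sV$ and let $K'/K$ be a finite Galois extension. For $z\in K'$, we write $\pol_v(z)$ for the maximum of $-v'(z)$ over the $\bQ$-valued valuations $v'$ of $K'$ which extend $v$. If $\sigma_i(z)\in K$ are the elementary symmetric functions of the conjugates of $z$, then
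\begin{equation}\label{polsym}
\pol_v(z)=\max_{i\geq1}\ \pol_v(\sigma_i(z))/i .
\end{equation}

\subsection{}\label{notsystem}
Let $Z$ be a smooth affine variety of dimension $d$. We write $Z^\an$ for the set of ultrametric multiplicative seminorms on $\sO(Z)$ which are trivial on the base field. Every real valuation of the function field gives a point of $Z^\an$.

A \emph{system} on $Z$ is a finite dimensional subspace $W\subseteq\sO(Z)$ containing $1$. It defines a function $|W|=\max_{w\in W}|w|\geq1$ on $Z^\an$. The product $WE$ of two systems is spanned by the products of their elements, and $|WE|=|W|\,|E|$.

A system $W$ is \emph{generating} if it generates the algebra $\sO(Z)$. It then embeds $Z$ in a projective space. We write $Z_W$ for the normalization of the closure of $Z$. The space $W$ generates the ample sheaf $\sO(1)$ on $Z_W$, and $Z_W-Z$ is the zero locus of the section $1\in W$. We put
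$$\deg W=(\sO(1)^d)=\lim_m d!\,\dim(W^m)/m^d .$$

\subsection{}\label{nottaylor}
\emph{Coordinates} on $Z$ are functions $x=(x_1,\dots,x_d)$ which define an \'etale map to $\bA^d$. They determine a unique algebra homomorphism
$$\tau_x:\sO(Z)\to\sO(Z)[[h_1,\dots,h_d]],\qquad\tau_x(z)=\sum_\alpha\partial_x^{[\alpha]}(z)\,h^\alpha ,$$
which is the identity modulo $h$ and sends $x_i$ to $x_i+h_i$. It extends to the function field. The same functions are coordinates on every \'etale cover of $Z$, where $\tau_x$ commutes with the covering automorphisms.

Let $Z'$ be a smooth affine variety with coordinates $y$, possibly over a larger field, and let $Z'\to Z$ be a morphism. Omitting pull-backs from the notation, we have
\begin{equation}\label{chain}
\tau_y(z)=\sum_\alpha\partial_x^{[\alpha]}(z)\,(\tau_y(x)-x)^\alpha\qquad(z\in\sO(Z)).
\end{equation}
Indeed, both sides are homomorphisms which agree modulo $h$ and on the $x_i$.

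\section{Preliminaries in geometry}

We begin with a version of Eisenstein's theorem on algebraic power series.

\begin{lemma}\label{eisenstein}
Let $Z$ be a smooth affine variety with coordinates $x$, and $E_0$ a system on $Z$. There is a system $E$ such that $|\partial_x^{[\alpha]}s|\leq|E|^{|\alpha|}$ on $Z^\an$ for all $s\in E_0$ and $\alpha\neq0$.
\end{lemma}

\begin{proof}
By \cite[Tag 00U9]{Stacks}, we can write $\sO(Z)=k[x][s_1,\dots,s_r]/(P_1,\dots,P_r)$ with $(\partial P_i/\partial s_j)$ invertible in $\sO(Z)$. After adding variables and relations, we may assume that a basis of $E_0$ occurs among the $s_j$. The vector $\delta=\tau_x(s)-s$ has no constant term and satisfies $P(x+h,s+\delta)=0$. Multiplying by the inverse Jacobian matrix, we get $\delta=Q(h,\delta)$. Here $Q$ is a vector of polynomials over $\sO(Z)$ whose monomials $h^\gamma\delta^\nu$ satisfy $2|\gamma|+|\nu|\geq2$.

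Let $E_1$ be the span of $1$ and of the coefficients of $Q$. By induction on $|\alpha|$, the coefficients of $h^\alpha$ in $\delta$ lie in $E_1^{2|\alpha|-1}$, because $1+2(|\alpha|-|\gamma|)-|\nu|\leq2|\alpha|-1$. We take $E=E_1^2$.
\end{proof}

\subsection{}\label{frobsetup}
Let $U$ be a smooth affine variety with function field $K$. The ring $\sO(U)$ is a finitely generated projective module over its subring of $p$-th powers. Hence there are finitely many $e_j\in\sO(U)$ and additive maps $\phi_j:\sO(U)\to\sO(U)$ such that
\begin{equation}\label{dualbasis}
\phi_j(g^ps)=g\,\phi_j(s)\qquad\text{and}\qquad s=\sum_je_j\,\phi_j(s)^p .
\end{equation}
The $\phi_j$ extend to $K$. We fix a generating system $E_U$ containing the $e_j$.

For $v\in\sV$, the valuation ring $\sO_v$ is finite over $\sO_v^p$, so the poles of $\phi_j(\sO_v)$ are bounded. Therefore there is a function $b:\sV\to\bR_{\geq0}$ such that
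\begin{equation}\label{phibound}
\pol_v(\phi_j(s))\leq\pol_v(s)/p+b(v)/2\qquad\text{for all }s\in K .
\end{equation}
For a subset $S\subseteq\sV$ and a function $N:S\to\bR_{\geq0}$, put
$$L_S(N)=\{s\in\sO(U)\ :\ \pol_v(s)\leq N(v)\text{ for all }v\in S\}.$$
We call $S$ \emph{sufficient} if it contains the boundary divisors of some normal projective compactification of $U$. In that case $L_S(N)$ is a system.

\begin{proposition}\label{frobenius}
Let $S$ be sufficient, $N:S\to\bR_{\geq0}$ a function and $m>0$ a real number. Let $V\to U$ be a connected Galois \'etale cover and $z\in\sO(V)$. If $\pol_v(z)\leq mN(v)$ for all $v\in S$, then
$$|z|\leq\big(|L_S(N+b)|\cdot|E_U|\big)^m\qquad\text{on }V^\an .$$
\end{proposition}

\begin{proof}
Put $W=L_S(N+b)$ and let $q=p^i$. Iterating \eqref{dualbasis} gives $s=\sum_Je_J\,\phi_J(s)^q$, where $\phi_J$ is a composite of $i$ of the maps $\phi_j$ and $e_J\in E_U^q$. By \eqref{phibound}, we have $\pol_v(\phi_J(s))\leq\pol_v(s)/q+b(v)$. Thus, if $s\in L_S(qN)$, then $\phi_J(s)\in W$ and $|s|\leq(|W|\,|E_U|)^q$.

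If $s\in L_S(mN)$, this applies to $s^{\lfloor q/m\rfloor}$. Letting $q\to\infty$, we get $|s|\leq(|W|\,|E_U|)^m$. Finally, $\sigma_i(z)\in L_S(imN)$ by \eqref{polsym}, and $|z|\leq\max_i|\sigma_i(z)|^{1/i}$.
\end{proof}

\begin{lemma}\label{subvariety}
Let $X$ be a projective variety of dimension $n$, $A$ an ample divisor and $Z$ a closed subvariety of dimension $d$. There is a constant $\delta$ with the following property. Let $\widetilde X\to X$ be a birational morphism of projective varieties which is an isomorphism near the generic point of $Z$. Let $\widetilde Z$ be the strict transform of $Z$ and $P$ a nef divisor on $\widetilde X$. Then $(P^d\cdot\widetilde Z)\leq\delta\,(P^d\cdot A^{n-d})$.
\end{lemma}

\begin{proof}
Choose closed subvarieties $Z=Z_d\subset\dots\subset Z_n=X$ with $\dim Z_j=j$. For $d\leq j<n$, choose a non-zero section of some $\sO(m_jA)$ on $Z_{j+1}$ which vanishes on $Z_j$. Its pull-back to $\widetilde Z_{j+1}$ defines an effective divisor containing $\widetilde Z_j$. As $P$ and the pull-back of $A$ are nef,
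$$(P^d\cdot A^{j-d}\cdot\widetilde Z_j)\leq m_j\,(P^d\cdot A^{j+1-d}\cdot\widetilde Z_{j+1}).$$
We take $\delta=\prod m_j$.
\end{proof}

\section{Complements in ramification theory}

The following known statement is our link with the Abbes--Saito filtration.

\begin{theorem}[\cite{Hu,Sai}]\label{curves}
Let $X$ be a smooth variety, $D$ a smooth irreducible divisor and $\sF$ a local system on $X-D$. Consider smooth curves $Y\subseteq X$ meeting $D$ transversally at a closed point $y$.
\begin{itemize}
\item[(1)] We always have $\rc_y(\sF|_{Y-D})\leq\rc_D(\sF)$.
\item[(2)] For $y$ in a dense open subset of $D$, equality holds whenever the tangent line of $Y$ lies in none of finitely many hyperplanes of $T_yX$.
\end{itemize}
\end{theorem}

Part (1) is a case of \cite[Theorem 1.5]{Hu}. By \cite[Proposition 3.8, Corollary 3.9]{Sai}, equality holds if the ramification is non-degenerate at $y$ and $Y$ is transversal to the singular support. For general $y$ the first condition holds, and the fibre of the singular support at $y$ is contained in finitely many lines by \cite[Theorem 1.3]{Bei}. This gives (2).

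\begin{lemma}\label{localcurve}
Let $L/k((s))$ be a finite Galois extension, $v$ its valuation with $v(s)=1$, and $c$ the conductor of a faithful representation of its Galois group. Let $\tau=\sum_m\partial^{[m]}h^m:L\to L[[h]]$ be the homomorphism which extends the substitution $s\mapsto s+h$ and is the identity modulo $h$.
\begin{itemize}
\item[(1)] For $z\in\sO_L$ and $m\geq0$, we have $v(\partial^{[m]}z)\geq-cm$.
\item[(2)] Let $\rho\geq1$. If $v(\partial^{[m]}z)\geq-\rho m-O(1)$ for each $z\in L$, then $c\leq\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
Both parts are clear for the trivial extension, where $c=1$. Otherwise, write $L=k((u))$ and $s=\varphi(u)$. Among the elements $\sigma u-u$ with $\sigma\neq1$, let $\pi$ be one of largest valuation. Herbrand's formula \cite[IV, \S3, Lemme 3]{Serre} gives
$$c=v(\pi)+\sum_{\sigma\neq1}v(\sigma u-u).$$
The series $\Phi(w)=\varphi(u+w)-\varphi(u)\in\sO_L[[w]]$ has Weierstrass degree $[L:k((s))]$ and vanishes at every $\sigma u-u$. So it is a unit times $\prod_\sigma(w-(\sigma u-u))$. Put $\gamma=\pi\Phi'(0)$ and $\Theta(w)=\Phi(\pi w)/\gamma$. Then $v(\gamma)=c$ and $\Theta\in w+w^2\sO_L[[w]]$. The reduction $\overline\Theta$ is that of $w\prod_{\sigma\neq1}(1-\pi w/(\sigma u-u))$, which is a polynomial of degree at least $2$.

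Let $\omega\in\sO_L[[w]]$ be the compositional inverse of $\Theta$. Since $\Phi(\tau(u)-u)=h$, we have $\tau(u)=u+\pi\,\omega(h/\gamma)$. Hence $\tau$ maps $k[[u]]$ into $\sO_L[[h/\gamma]]$, which is (1).

If the hypothesis of (2) held with $\rho<c$, the coefficients of $\omega$ would tend to $0$. Then $\overline\omega$ would be a polynomial with $\overline\Theta(\overline\omega(w))=w$. This contradicts $\deg\overline\Theta\geq2$.
\end{proof}

\subsection{}\label{adapted}
Let $U$ be a smooth variety with function field $K$ and let $v\in\sV$. There is a smooth affine model $X_0$ of $K$, with coordinates $t=(t_1,\dots,t_n)$, such that $D_0=\{t_1=0\}$ is the prime divisor of $v$ and $X_0-D_0$ is open in $U$. We say that $t$ is \emph{adapted} to $v$. Clearly
\begin{equation}\label{trivialbound}
\pol_v(\partial_t^{[\alpha]}s)\leq\pol_v(s)+|\alpha|\qquad\text{for }s\in K .
\end{equation}

\begin{proposition}\label{taylor}
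Let $\sF$ be a local system on $U$ with monodromy cover $V$, and let $t$ be adapted to $v$.
\begin{itemize}
\item[(1)] For $z\in k(V)^\times$, we have $\pol_v(\partial_t^{[\alpha]}z)\leq\lceil\pol_v(z)\rceil+\rc_v(\sF)\,|\alpha|$.
\item[(2)] Let $z_1,\dots,z_r$ generate the $K$-algebra $k(V)$ and let $\rho\geq1$. If $\pol_v(\partial_t^{[\alpha]}z_j)\leq\rho|\alpha|+O(1)$ for all $j$, then $\rc_v(\sF)\leq\rho$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $V_0$ be the part of $V$ above $X_0-D_0$. After shrinking $X_0$, we may assume that $z\in\sO(V_0)$ and that the $z_j$ generate $\sO(V_0)$ over $\sO(X_0-D_0)$.

For $y\in D_0(k)$ and $\zeta\in k^n$ with $\zeta_1=1$, the equation $t=t(y)+s\zeta$ defines a smooth curve $Y$ through $y$, transversal to $D_0$, with parameter $s$. The fibre of $V_0$ over $k((s))$ is the spectrum of a product $L_Y$ of copies of a Galois extension, whose group acts faithfully on the stalk of $\sF$. Let $\pol_Y$ be the largest pole order on the factors of $L_Y$. By \eqref{polsym}, every $z'\in\sO(V_0)$ satisfies $\pol_Y(z')\leq\pol_v(z')$, with equality for $y$ in a dense open subset of $D_0$ depending on $z'$. By \eqref{chain},
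\begin{equation}\label{directional}
\partial_s^{[m]}(z'|_Y)=\Big(\sum_{|\alpha|=m}\zeta^\alpha\,\partial_t^{[\alpha]}z'\Big)\Big|_Y .
\end{equation}

(1) By \eqref{trivialbound} and the Leibniz rule, we may multiply $z$ by a power of $t_1$ and assume that $\lceil\pol_v(z)\rceil=0$. Fix $m$. The elements $z_\zeta=\sum_{|\alpha|=m}\zeta^\alpha\partial_t^{[\alpha]}z$ span the same $k$-vector space as the $\partial_t^{[\alpha]}z$ with $|\alpha|=m$. So it suffices to bound $\pol_v(z_\zeta)$. For general $y$ it equals $\pol_Y(z_\zeta)$. This is at most $m\,\rc_v(\sF)$ by \eqref{directional}, Lemma \ref{localcurve}(1) and Theorem \ref{curves}(1).

(2) Choose $(y,\zeta)$ for which equality holds in Theorem \ref{curves}(2). Since $\rho\geq1$, the elements $z'\in L_Y$ with $\pol_Y(\partial_s^{[m]}z')\leq\rho m+O(1)$ form a $k((s))$-subalgebra. It contains the $z_j$ by \eqref{directional}, so it is $L_Y$. We conclude by Lemma \ref{localcurve}(2).
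\end{proof}

\begin{corollary}\label{taylorx}
Let $U$ be a smooth affine variety with coordinates $x$. There is a function $a:\sV\to\bR_{\geq1}$ such that the following holds for every $v\in\sV$ and every local system $\sF$ on $U$, with monodromy cover $V$.
\begin{itemize}
\item[(1)] For $z\in k(V)^\times$, we have $\pol_v(\partial_x^{[\alpha]}z)\leq\lceil\pol_v(z)\rceil+(\rc_v(\sF)+a(v))|\alpha|$.
\item[(2)] Let $z_1,\dots,z_r$ generate the $K$-algebra $k(V)$ and let $\rho\geq0$. If $\pol_v(\partial_x^{[\alpha]}z_j)\leq\rho|\alpha|+O(1)$ for all $j$, then $\rc_v(\sF)\leq\rho+a(v)$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $t$ be adapted to $v$. We apply Lemma \ref{eisenstein} on an affine open subset where both $x$ and $t$ are coordinates. It gives $a(v)\geq1$ such that $\pol_v(\partial_x^{[\alpha]}t_i)$ and $\pol_v(\partial_t^{[\alpha]}x_i)$ are at most $a(v)|\alpha|$ for $\alpha\neq0$. By \eqref{chain}, a bound $m_0+\rho|\alpha|$ with $\rho\geq0$ in one set of coordinates gives the bound $m_0+(\rho+a(v))|\alpha|$ in the other. We then apply Proposition \ref{taylor}.
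\end{proof}

\begin{lemma}\label{artinschreier}
Let $v\in\sV$.
\begin{itemize}
\item[(1)] For $f\in K$, we have $\rc_v(\sL_\psi(f))\leq\max(0,\pol_v(f))+1$.
\item[(2)] Let $x\in K$ with $dx\neq0$. Then $\rc_v(\sL_\psi(xg^p))-p\max(0,\pol_v(g))$ is bounded independently of $g\in K$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $t$ be adapted to $v$ and $z^p-z=f$. We have $\tau_t(z)-z=-\sum_{j\geq0}(\tau_t(f)-f)^{p^j}$. So (1) follows from \eqref{trivialbound} and Proposition \ref{taylor}(2).

For (2), put $f=xg^p$. By (1), it remains to prove a lower bound when $\pol_v(g)$ is large. Choose a variable $t_i$ with $\partial x/\partial t_i\neq0$, and write $\partial^{[m]}$ for the divided derivatives in this variable. Put $\rho=\pol_v(\partial^{[1]}f)=p\pol_v(g)+\pol_v(\partial^{[1]}x)$. For $\pol_v(g)$ large, $p(\rho-1)>\pol_v(f)\geq0$. Then $\pol_v(\partial^{[p^j]}f)<p^j\rho$ for $j\geq1$, by \eqref{trivialbound}. The relations
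$$\partial^{[1]}z=-\partial^{[1]}f,\qquad\partial^{[p^j]}z=(\partial^{[p^{j-1}]}z)^p-\partial^{[p^j]}f$$
give $\pol_v(\partial^{[p^j]}z)=p^j\rho$ for all $j$. By Proposition \ref{taylor}(1), the conductor is at least $\rho$.
\end{proof}

\subsection{}\label{notpsi}
Put $T=\Spec k[[u]]$, with geometric generic point $\bar\eta$. Let $\overline Z$ be a variety, $Z$ an open subset, $f\in\sO(Z)$ and $\sF$ a local system on $Z$. Extend $\sF\otimes\sL_\psi(f/u)$ by zero to the generic fibre of $\overline Z\times_kT$. We write $\Psi(\sF,f)$ for its complex of nearby cycles on $\overline Z$. On $Z$, we have $\Psi(\sF,f)=\sF\otimes\Psi(\Lambda,f)$. If $\overline Z$ is proper, then
\begin{equation}\label{properpsi}
R\Gamma_c\big(Z_{\bar\eta},\sF\otimes\sL_\psi(f/u)\big)=R\Gamma\big(\overline Z,\Psi(\sF,f)\big).
\end{equation}
The next lemma says that $\Psi(\sF,f)$ vanishes if a formal flow preserves $\sF$ and moves $f$ at unit speed. The idea is related to the use of dilatations in \cite{Sai}.

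\begin{lemma}\label{flow}
Let $\overline Z=\Spec R$ be a normal affine variety, $0\neq\varpi\in R$ and $Z=\Spec R[1/\varpi]$. Let $V\to Z$ be a connected Galois \'etale cover with group $\Gamma$ which trivializes $\sF$, and let $R'$ be the normalization of $R$ in $V$. Assume that there is a $\Gamma$-equivariant $k$-algebra homomorphism $\tau:R'\to R'[[h]]$, equal to the identity modulo $h$, such that
$$\tau(\varpi)\in\varpi\cdot R[[h]]^\times\qquad\text{and}\qquad\tau(f)-f\in h\cdot R[[h]]^\times .$$
Then $\Psi(\sF,f)=0$ on $\overline Z$.
\end{lemma}

\begin{proof}
Let $\lambda$ be a new variable. Put $\widehat R=R[\lambda][[u]]$ and $\widehat R'=R'[\lambda][[u]]=R'\otimes_R\widehat R$. The substitution $h=u\lambda$ in $\tau$ defines a continuous $k[\lambda][[u]]$-algebra endomorphism $\theta$ of $\widehat R'$. It is the identity modulo $u$, so it is an automorphism. It commutes with $\Gamma$ and multiplies $\varpi$ by a unit. Hence it induces a $T$-automorphism of $\Spec\widehat R$ which preserves the open subset $\{\varpi\neq0\}$ and lifts to the pull-back of the $\Gamma$-torsor $V$.

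Write $\tau(f)-f=h\,\kappa(h)$ with $\kappa\in R[[h]]^\times$. Let $\sG$ be the pull-back to $\Spec\widehat R[1/u]$ of the extension by zero considered in \ref{notpsi}. Since $\theta(f/u)-f/u=\lambda\kappa(u\lambda)$, we have
$$\theta^*\sG\simeq\sG\otimes\sL_\psi(\lambda\kappa(u\lambda)).$$
The last factor is locally constant on all of $\Spec\widehat R$, and $\theta$ is the identity on the special fibre $\overline Z\times\bA^1$. Therefore
$$R\Psi(\sG)\simeq R\Psi(\sG)\otimes\sL_\psi(\lambda\kappa(0)).$$

The ring $R[\lambda]\otimes_kk[[u]]$ is excellent, and $\widehat R$ is its $u$-adic completion. So $\Spec\widehat R\to\overline Z\times_kT$ is a regular morphism. By Popescu's theorem \cite[Tag 07GC]{Stacks} and smooth base change, $R\Psi(\sG)$ is the pull-back of $\Psi(\sF,f)$. Let $M$ be the stalk of a cohomology sheaf of $\Psi(\sF,f)$ at a closed point $z$. On $\{z\}\times\bA^1$, the constant sheaf $M$ is isomorphic to $M\otimes\sL_\psi(c\lambda)$, where $c\in k^\times$ is the value of $\kappa(0)$ at $z$. This forces $M=0$.
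\end{proof}

\begin{lemma}[cf. \cite{Lau,Fu}]\label{milnor}
Let $Z$ be a smooth variety of dimension $d\geq1$ and $f\in\sO(Z)$. The complex $\Psi(\Lambda,f)$ vanishes where $df\neq0$. At an isolated zero $z$ of $df$, its stalk is concentrated in degree $d$, and its dimension is the length $\mu$ at $z$ of the zero scheme of $df$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{flow}, with $\varpi=1$ and with the Taylor expansion in a local coordinate $x_i$ for which $\partial f/\partial x_i$ is a unit. Near $z$, the complex $\Psi(\Lambda,f)[d]$ is then a perverse sheaf supported at $z$. It remains to compute the Euler characteristic of its stalk.

We may assume that $f(z)=0$. Let $S$ be the strict localization of $\bA^1=\Spec k[s]$ at $0$, and $P$ the direct image of $\Lambda$ by $Z_{(z)}\to S$. The cone of $\Lambda\to P$ is $\Phi_![1-d]$, where $\Phi$ is the space of vanishing cycles and $\Phi_!$ is its extension by zero. By Deligne's Milnor formula \cite[Th\'eor\`eme 2.4]{Del73}, we have $\dim\Phi+\mathrm{sw}\,\Phi=\mu$.

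As $f$ is smooth on a punctured neighbourhood of $z$, the formation of $P$ commutes with change of the strictly local base \cite[Proposition 6.1]{Org}. Let $S'$ be the strict localization of $\bA^1\times_kT$ at the origin. By the projection formula,
$$\Psi(\Lambda,f)_z=R\Gamma\big(S'_{\bar\eta},P\otimes\sL_\psi(s/u)\big).$$
The constant sheaf contributes $0$, by the first assertion for the function $s$. The contribution of $\Phi_!$ is the local Fourier transform of $\Phi$ from $0$ to $\infty$, placed in degree $1$. Its Euler characteristic is $-(\dim\Phi+\mathrm{sw}\,\Phi)$ by \cite[Th\'eor\`eme 2.4.3]{Lau}, applied to the free module of $\ell$-adic vanishing cycles which lifts $\Phi$. Hence the stalk has Euler characteristic $(-1)^d\mu$.
\end{proof}

\section{Proof of the main theorems}

\subsection{}{\bf Proof of Theorem \ref{thmA}.}
We construct one error function for each part, and take their maximum.

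(i) Assume first that $U$ has coordinates $x$. Let $a$ be as in Corollary \ref{taylorx}, and $b$, $E_U$ as in \ref{frobsetup}. Given $\sF$, put
$$N(v)=\rc_v(\sF)+a(v)\qquad\text{and}\qquad W=L_\sV(N+b).$$
By definition, $\pol_v(W)\leq\rc_v(\sF)+a(v)+b(v)$ for all $v$.

For the opposite inequality, fix $v_0\in\sV$. The space $W$ is the filtered intersection of the finite dimensional spaces $L_S(N+b)$, for $S$ finite and sufficient. So $W=L_S(N+b)$ for one such $S$. Let $z_1,\dots,z_r$ generate the ring of the monodromy cover of $\sF$. As $S$ is finite, Corollary \ref{taylorx}(1) gives $m_0>0$ such that
$$\pol_v(\partial_x^{[\alpha]}z_j)\leq(|\alpha|+m_0)N(v)\qquad\text{for all }\alpha,\ j\text{ and }v\in S .$$
Proposition \ref{frobenius}, evaluated at the extensions of $v_0$, then gives
$$\pol_{v_0}(\partial_x^{[\alpha]}z_j)\leq(|\alpha|+m_0)\big(\pol_{v_0}(W)+\pol_{v_0}(E_U)\big).$$
By Corollary \ref{taylorx}(2), we obtain $\rc_{v_0}(\sF)\leq\pol_{v_0}(W)+\pol_{v_0}(E_U)+a(v_0)$.

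In general, choose $0\neq g\in\sO(U)$ such that $U_0=U[1/g]$ has coordinates. Let $\epsilon_0$ be the error function of $U_0$, and $W_0$ the system attached to $\sF|_{U_0}$. If $v$ is a component of $U-U_0$, then $\rc_v(\sF)=1$, so $\pol_v(W_0)\leq1+\epsilon_0(v)$. Hence $g^mW_0\subseteq\sO(U)$ for an integer $m\geq0$ independent of $\sF$. The system $W=k+g^mW_0$ satisfies \eqref{approx} with error $\epsilon_0(v)+m|v(g)|$.

(ii) Fix $x\in\sO(U)$ with $dx\neq0$. Let $(s_i)$ be a basis of $W$. Put $g_{ij}=\phi_j(s_i)$ and $\sF=\bigoplus_{i,j}\sL_\psi(xg_{ij}^p)$. By \eqref{dualbasis} and \eqref{phibound}, the number $p\max_{i,j}\max(0,\pol_v(g_{ij}))$ differs from $\pol_v(W)$ by an amount bounded in terms of $v$ only. By Lemma \ref{artinschreier}(2), the same is true of its difference with $\rc_v(\sF)$.
\hfill$\Box$

\subsection{}\label{proofBi}{\bf Proof of Theorem \ref{thmB}(i).}
Choose a dense affine open subset $U_0\subseteq U$, and let $(D_v)_{v\in S}$ be the prime divisors contained in $X-U_0$. Given $\sF$, let $W$ be the system on $U_0$ provided by Theorem \ref{thmA}(i). Put $N_W=\sum_{v\in S}\pol_v(W)D_v$. The space $W\subseteq H^0(X,N_W)$ contains $1$ and attains each allowed pole order. So $|N_W|$ has no fixed component.

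The Weil divisor $\lceil\rC_X(\sF)\rceil-N_W$ is supported on the $D_v$, with coefficients bounded independently of $\sF$. It therefore belongs to a fixed finite set. Let $A$ be any ample Cartier divisor. For all large $m$, the sheaf $\sO_X(N+mA)$ is globally generated for every $N$ in this finite set. Thus (i) holds with $H=mA$ for all large $m$.
\hfill$\Box$

\medskip
The next proposition is the main step toward (ii). It does not involve a given compactification, so it can be applied to subvarieties.

\begin{proposition}\label{morse}
Let $Z$ be a smooth affine variety of dimension $d$ with coordinates $y$, and put $\|y\|=\max(1,|y_1|,\dots,|y_d|)$. Let $V\to Z$ be a connected Galois \'etale cover which trivializes a local system $\sF$, and let $z_1,\dots,z_r$ generate $\sO(V)$ over $\sO(Z)$. Let $W$ be a generating system on $Z$. Assume that there is an integer $m_0\geq0$ such that
\begin{align}
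\|y\|\cdot|\partial_y^{[\beta]}w|&\leq|W|^{2|\beta|}&&\text{on }Z^\an,\text{ for all }w\in W\text{ and }\beta\neq0,\label{hyp1}\\
|\partial_y^{[\beta]}z_j|&\leq|W|^{p|\beta|+m_0}&&\text{on }V^\an,\text{ for all }j\text{ and }\beta.\label{hyp2}
\end{align}
Then $\dim H^d_c(Z,\sF)\leq p^d\deg(W)\cdot\rk\sF$.
\end{proposition}

\begin{proof}
The case $d=0$ is clear, so let $d\geq1$. As $Z_W-Z$ has dimension $d-1$, general elements $g_1,\dots,g_d\in W$, seen as sections of $\sO(1)$, have no common zero on it. Their common zero scheme is then proper and affine, hence finite, and its length is $\deg W$. Put
$$f=\sum_{i=1}^dy_i\,g_i^p .$$
Then $df=\sum g_i^p\,dy_i$, and the zero scheme of $df$ is finite of length $p^d\deg W$.

\emph{Step 1. The complex $\Psi(\sF,f)$ vanishes on $Z_W-Z$.}
It suffices to prove that it vanishes on the affine open subset $\Spec R$ of $Z_W$ where a given $g_i$ generates $\sO(1)$. The ring $R$ is the normalization of $R_0=k[W/g_i]$. For $\varpi=1/g_i$, we have $\Spec R[1/\varpi]=Z\cap\Spec R$. Let $R'$ be the normalization of $R$ in $k(V)$. Write $\partial^{[m]}$ for the divided derivatives in the variable $y_i$, and consider the Galois equivariant homomorphism
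$$\tau:k(V)\to k(V)[[h]],\qquad\tau(z)=\sum_{m\geq0}\partial^{[m]}(z)\,\varpi^{pm}h^m .$$
We check the hypotheses of Lemma \ref{flow}.

At the valuation of any height one prime of $R$ or $R'$, we have $|W|=|\varpi|^{-1}$. Since $R$ is normal and $p\geq2$, the inequality \eqref{hyp1} gives
\begin{equation}\label{smallmove}
\tau(w)-w\in hR[[h]]\quad\text{and}\quad y_j(\tau(w)-w)\in hR[[h]]\qquad(w\in W,\ 1\leq j\leq d).
\end{equation}
In particular $\varpi\tau(g_i)\in1+hR[[h]]$. Hence $\tau(\varpi)\in\varpi R[[h]]^\times$ and $\tau(R_0)\subseteq R[[h]]$.

Likewise, \eqref{hyp2} gives $\tau(z_j)\in\varpi^{-m_0}R'[[h]]$. The field $k(V)$ is generated by $R_0$ and the $z_j$, so $\tau$ maps it into the fraction field of $R'[[h]]$. The ring $R'$ is integral over $R_0$, and $R'[[h]]$ is normal because $R'$ is noetherian and normal. Therefore $\tau(R')\subseteq R'[[h]]$.

Finally, $\tau(y_i)=y_i+\varpi^ph$ and $\tau(y_j)=y_j$ for $j\neq i$. Thus
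$$\tau(f)-f=h\,\big(\varpi\tau(g_i)\big)^p+\sum_jy_j\big(\tau(g_j)-g_j\big)^p .$$
By \eqref{smallmove}, the last sum lies in $h^2R[[h]]$. So $\tau(f)-f\in hR[[h]]^\times$, and Lemma \ref{flow} applies.

\emph{Step 2. Removing the twist.}
By Step 1, Lemma \ref{milnor} and \eqref{properpsi},
\begin{equation}\label{genericrank}
\dim H^d_c\big(Z_{\bar\eta},\sF\otimes\sL_\psi(f/u)\big)=p^d\deg(W)\cdot\rk\sF .
\end{equation}
Let $\mathrm{pr}:Z\times\bA^1\to\bA^1=\Spec k[t]$ be the projection. It is affine, and $\sF\otimes\sL_\psi(tf)[d+1]$ is perverse. By Artin's theorem \cite[4.1.2]{BBD}, the image of this complex by $R\mathrm{pr}_!$ lies in perverse degrees $\geq0$. So the sheaf $R^d\mathrm{pr}_!(\sF\otimes\sL_\psi(tf))$ has no non-zero section with finite support. Its stalk at $t=0$, which is $H^d_c(Z,\sF)$, therefore injects into its geometric generic stalk. The dimension of the latter is given by \eqref{genericrank}, with $t=1/u$.
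\end{proof}

\subsection{}\label{charts}
We return to the situation of Theorem \ref{thmB}. There are an ample Cartier divisor $A$ and finitely many effective divisors $A_\mu\sim A$ such that the affine open subsets $U_\mu=X-A_\mu$ lie in $U$, cover $U$ and have coordinates. We fix such coordinates. Let $S_\mu$ be the set of components of $A_\mu$. Let $a_\mu$ and $b_\mu$ be the functions attached to $U_\mu$ in Corollary \ref{taylorx} and in \ref{frobsetup}. After multiplying $A$ and all $A_\mu$ by an integer, we may assume that
\begin{equation}\label{largeA}
\text{the multiplicity of }A_\mu\text{ at }v\in S_\mu\text{ is at least }\max(1+a_\mu(v),\,b_\mu(v)).
\end{equation}
By a \emph{cell} we mean a smooth affine variety $Z$ over an algebraically closed extension $k'$ of $k$, equipped with coordinates and with an immersion in some $U_\mu\otimes_kk'$.

\begin{lemma}\label{cells}
There is a finite family of cells $Z_\lambda$, of dimensions $d_\lambda$, exactly one of which has dimension $n$, such that for every $\Lambda$ and every local system $\sF$ on $U$,
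$$\rB(U,\sF)\leq\sum_\lambda\dim H^{d_\lambda}_c(Z_\lambda,\sF).$$
\end{lemma}

\begin{proof}
Every reduced subscheme of $U\otimes_kk'$ can be partitioned into cells, and $\rB$ is subadditive for partitions. A partition of $U$ has exactly one cell of dimension $n$. By induction on the dimension, it suffices to attach to each cell $Z$ of dimension $d\geq1$ a subscheme $Z'$ of dimension $<d$, over a larger field and independent of $\sF$, such that
$$\rB(Z,\sF)\leq\dim H^d_c(Z,\sF)+\rB(Z',\sF).$$

We use Deligne's weak Lefschetz argument (cf. \cite{Katz}). Choose an immersion $j:Z\to\bP^r$. Extend scalars to an algebraic closure of the function field of the dual projective space. Let $\Pi$ be the generic hyperplane and $Z'=Z\cap\Pi$, which is smooth. The universal hyperplane is smooth over $\bP^r$, so the formation of $Rj_*\sF^\vee$ commutes with restriction to $\Pi$. The complex $Rj_*\sF^\vee[d]$ lies in perverse degrees $\geq0$, and $\bP^r-\Pi$ is affine. Hence $H^i_c(\bP^r-\Pi,Rj_*\sF^\vee)=0$ for $i<d$. So $H^i(Z,\sF^\vee)\to H^i(Z',\sF^\vee)$ is injective for $i<d$. For $i>d$, we have $H^i(Z,\sF^\vee)=0$ because $Z$ is affine. Poincar\'e duality on $Z$ and $Z'$ gives the inequality.
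\end{proof}

\begin{proposition}\label{cellbound}
Let $Z\to U_\mu\otimes_kk'$ be a cell of dimension $d$. There is a generating system $E_Z$ on $Z$ such that, for every $\Lambda$ and every local system $\sF$ on $U$,
$$\dim H^d_c(Z,\sF)\leq p^d\deg(W_\mu E_Z)\cdot\rk\sF,\qquad\text{where}\quad W_\mu=H^0\big(X,\lfloor\rC_X(\sF)/p\rfloor+3A_\mu\big).$$
Here $W_\mu\subseteq\sO(U_\mu)$ is restricted to $Z$, and products are spanned over $k'$.
\end{proposition}

\begin{proof}
Let $x$ and $y$ be the coordinates of $U_\mu$ and $Z$. By Lemma \ref{eisenstein}, there is a generating system $E$ on $Z$, containing the $y_i$ and the restriction of $E_{U_\mu}$, such that $|\partial_y^{[\beta]}x_i|\leq|E|^{|\beta|}$ for $\beta\neq0$. Every system is contained in a power of $E$. So the same lemma gives an integer $\kappa\geq3$ such that
\begin{equation}\label{boundE}
|\partial_y^{[\beta]}s|\leq|E|^{1+\kappa|\beta|}\qquad\text{for all }s\in E\text{ and all }\beta .
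\end{equation}
We put $E_Z=E^{\kappa+1}$. It does not depend on $\sF$.

Given $\sF$, put $C=\rC_X(\sF)$ and $N=C/p+2A_\mu$, which we view as a function on $S_\mu$. By \eqref{largeA}, we have $L_{S_\mu}(N+b_\mu)\subseteq L_{S_\mu}(N+A_\mu)=W_\mu$. Let $z_1,\dots,z_r$ generate the ring of the monodromy cover $V$ of $\sF|_{U_\mu}$.

We apply Corollary \ref{taylorx}(1) to the constant sheaf and to $\sF$, and use \eqref{largeA}. For $w\in W_\mu$ and $\alpha\neq0$, the poles of $\partial_x^{[\alpha]}w$ along $S_\mu$ are bounded by
$$N+(1+|\alpha|)A_\mu\leq2|\alpha|N .$$
For some integer $m_0>0$ depending on $\sF$, those of $\partial_x^{[\alpha]}z_j$ are bounded by
$$|\alpha|(C+A_\mu)+m_0A_\mu\leq(p|\alpha|+m_0)N .$$
By Proposition \ref{frobenius},
$$|\partial_x^{[\alpha]}w|\leq\big(|W_\mu|\,|E_{U_\mu}|\big)^{2|\alpha|}\quad(\alpha\neq0),\qquad|\partial_x^{[\alpha]}z_j|\leq\big(|W_\mu|\,|E_{U_\mu}|\big)^{p|\alpha|+m_0}.$$
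These inequalities hold for all seminorms. So they restrict to $Z$ and to a connected component $V_Z$ of $V\times_{U_\mu}Z$. By \eqref{chain}, we get
\begin{align}
|\partial_y^{[\beta]}w|&\leq|W_\mu|^{2|\beta|}\,|E|^{3|\beta|}\qquad(\beta\neq0),\label{boundw}\\
|\partial_y^{[\beta]}z_j|&\leq\big(|W_\mu|\,|E|\big)^{p|\beta|+m_0}\,|E|^{|\beta|}.\label{boundz}
\end{align}

Put $W=W_\mu E_Z$, so that $|W|=|W_\mu|\,|E|^{\kappa+1}$. Then \eqref{boundz} implies \eqref{hyp2}. For $w'\in W$ and $\beta\neq0$, the Leibniz rule, \eqref{boundE} and \eqref{boundw} give
$$\|y\|\cdot|\partial_y^{[\beta]}w'|\leq|W_\mu|^{2|\beta|}\,|E|^{\kappa+2+\kappa|\beta|}\leq|W|^{2|\beta|},$$
which is \eqref{hyp1}. We conclude by Proposition \ref{morse}, applied over $k'$ to $V_Z\to Z$.
\end{proof}

\subsection{}{\bf Proof of Theorem \ref{thmB}(ii).}
Fix cells $Z_\lambda$ as in Lemma \ref{cells}. Let $\overline Z_\lambda$ be the closure of $Z_\lambda$ in the corresponding base change of $X$. By clearing denominators, we find an integer $m_1>0$ and, for each $\lambda$, a non-zero section $s_\lambda$ of $\sO(m_1A)$ on $\overline Z_\lambda$ such that $s_\lambda E_{Z_\lambda}\subseteq H^0(\overline Z_\lambda,m_1A)$. These data do not depend on $\sF$.

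Given $\sF$, put $C=\rC_X(\sF)$. All the spaces $W_\mu$ define the same complete linear system $|\lfloor C/p\rfloor+3A|$. It has no base point in $U$, because its member $\lfloor C/p\rfloor+3A_\mu$ does not meet $U_\mu$. Let $\widetilde X$ be the normalization of the graph of the associated rational map. The morphism $\widetilde X\to X$ is an isomorphism over $U$. Let $M$ be the pull-back to $\widetilde X$ of the hyperplane class, and put $P=M+m_1A$. This is a nef divisor.

Let $\widetilde Z_\lambda$ be the strict transform of $\overline Z_\lambda$, and $\mu$ the index of the chart of $Z_\lambda$. We view $W_\mu$ as a space of sections of $M$. Then multiplication by $s_\lambda^m$ embeds $(W_\mu E_{Z_\lambda})^m$ in $H^0(\widetilde Z_\lambda,mP)$. As $P$ is nef, it follows that
$$\deg(W_\mu E_{Z_\lambda})\leq(P^{d_\lambda}\cdot\widetilde Z_\lambda).$$
For the cell of dimension $n$, the right side is $(P^n)$. To the other cells we apply Lemma \ref{subvariety}. By Lemma \ref{cells} and Proposition \ref{cellbound}, there is an integer $m_2\geq1$, independent of $\sF$, such that
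$$\frac{\rB(U,\sF)}{\rk\sF}\leq p^n\Big((P^n)+m_2\sum_{d<n}(P^d\cdot A^{n-d})\Big)\leq\big((pP+pm_2A)^n\big).$$
The last number is the volume of the nef divisor $pP+pm_2A$ on $\widetilde X$. The push-forward of $M$ to $X$ is the moving part of $|\lfloor C/p\rfloor+3A|$. Since push-forward does not decrease spaces of sections, this volume is at most
$$\vol\big(C+p(3+m_1+m_2)A\big).$$
Together with \ref{proofBi}, this shows that (i) and (ii) hold when $H$ is a large multiple of one of the $A_\mu$.
\hfill$\Box$

\subsection{}{\bf Proof of Theorem \ref{thmB}(iii).}
Let $U$ be affine, so that $D=X-U$, and let $S$ be the set of components of $D$. Choose $y_1,\dots,y_n\in\sO(U)$ which are coordinates on a dense affine open subset $U_0$. Given $N$, consider the generating system $W=L_S(N/p+b)\,E_U$. By Proposition \ref{frobenius}, every $s\in L_S(mN)$ satisfies $|s|\leq|W|^{pm}$. So $s$ is a section of $\sO(pm)$ on the normal variety $U_W$ of \ref{notsystem}. Hence $\vol(N)\leq p^n\deg W$.

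General elements $g_1,\dots,g_n\in W$ have no common zero on $U_W-U_0$. Put $f=\sum y_ig_i^p$. The zero scheme of $df$ in $U_0$ is finite of length $p^n\deg W$. By Lemma \ref{milnor}, its points are isolated in the support of the complex $\Psi(\Lambda,f)$ on $U_W$. They contribute a direct summand of dimension $p^n\deg W$ to $H^n(U_W,\Psi(\Lambda,f))$. By \eqref{properpsi} and constructibility,
$$\dim H^n_c(U,\sL_\psi(tf))\geq p^n\deg W\geq\vol(N)$$
for all but finitely many $t\in k$. The poles of $f$ are bounded by $N+(e-1)D$, for an integer $e\geq1$ independent of $N$. By Lemma \ref{artinschreier}(1), we have $\rC_X(\sL_\psi(tf))\leq N+eD$.
\hfill$\Box$

\subsection{}{\bf Proof of Corollary \ref{corA}.}
Put $C=\rC_X(\sF)$.

(1) The divisor $N+H$ is the sum of $\lceil C\rceil+H$, which has no fixed component, and of the effective divisor $N-\lceil C\rceil$. So $\Fix|N+H|\leq N-\lceil C\rceil$.

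(2) The union of the spaces $H^0(X,mD+H)$ has finite dimension, so its elements have bounded poles. By Theorem \ref{thmB}(i), it contains for each $i$ a function with a pole of order at least $\rc_{D_i}(\sF)$ along $D_i$. Thus $C$ is bounded, and Theorem \ref{thmB}(ii) gives the rest.

(3) Let $D'$ be the nef divisor and $c=\max_i\rc_{D_i}(\sF)\geq1$. Then $\vol(C+H)\leq((cD'+H)^n)$, which is a polynomial of degree $\nu$ in $c$.

(4) As $U$ is affine, there are $0\neq g\in\sO(U)$ and an integer $m_0$ such that $\mathrm{div}(g)\geq H-m_0N$. We may also assume that $eD\leq m_0N$. By Theorem \ref{thmB}(ii), the supremum is at most $\vol((m+m_0)N)=(m+m_0)^n\vol(N)$. For $m\geq m_0$, it is at least $(m-m_0)^n\vol(N)$, by Theorem \ref{thmB}(iii) applied to $(m-m_0)N$.
\hfill$\Box$

\subsection{}{\bf Proof of Corollary \ref{corB}.}
Let $X$ be a projective toric compactification of $U=\mathbb G_m^n$. In Theorem \ref{thmB}(ii), we may replace $H$ by a linearly equivalent effective torus invariant divisor. Let $m$ be prime to $p$, and let $[m]$ be the $m$-th power map of $U$. It is tamely ramified of index $m$ along each component of $D$. So $\rLC_X([m]^*\sF)=m\,\rLC_X(\sF)$ by \cite[Proposition 3.15]{AS}. Its Galois group has order prime to $p$, so $\chi_c(U,[m]^*\sF)=m^n\chi_c(U,\sF)$ by Deligne's theorem \cite{Ill}. Hence
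$$m^n\,|\chi_c(U,\sF)|\leq\vol\big(m\,\rLC_X(\sF)+D+H\big)\cdot\rk\sF .$$
The volume of a torus invariant divisor is $n!$ times the volume of its polytope. Dividing by $m^n$ and letting $m\to\infty$, we get $|\chi_c(U,\sF)|\leq n!\,\mathrm{Vol}(\Delta_X)\cdot\rk\sF$. Here $\Delta_X$ is defined by the inequalities $-\langle\xi,\nu\rangle\leq\rlc_\nu(\sF)$ for the rays $\nu$ of the fan of $X$. Finally, take a sequence of projective refinements of this fan in which every rational ray eventually appears. The corresponding polytopes decrease to $\Delta(\sF)$, and the corollary follows.
\hfill$\Box$

\end{document}
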